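\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\hslash}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Had}{\mathsf{H}}
\newcommand{\Res}{\mathsf{P}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sol}{Sol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

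\title[Dimension functions and gap labels]{Dimension functions and gap labels of
holomorphic maps between Heisenberg modules}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Dirac--Schr\"odinger operators \(x\pm d/dx\) make the Heisenberg modules over a
noncommutative torus into holomorphic vector bundles. We study the von Neumann dimensions
of the kernel and cokernel of a holomorphic map between such modules, as functions of the
deformation parameter \(t\). Over the rotation algebra \(A_t\) they are piecewise linear,
and for irrational \(t\) they lie in the range of the trace on \(\K_0\). We show that
both phenomena break down over the tensor powers \(A_t^{\otimes g}\). For \(g\ge 3\) we
construct a map whose cokernel has dimension comparable to \((\h-t)^{3/2}\) as \(t\)
increases to a real quadratic irrational \(\h\). This disproves the conjecture of Jiang
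and Pareschi that cohomological rank functions on abelian varieties are piecewise
polynomial, in every dimension in which it was open. For \(g\ge4\) the dimensions of
kernels at \(\h\) lie in no finitely generated group, and for \(g\ge 8\) they can be
transcendental. It follows that for \(g\ge4\) the t-structure of Polishchuk and Schwarz
has no analogue at \(\h\).
\end{abstract}

\maketitle

\section{Introduction}

The rotation algebra \(A_t\) acts on \(L^2(\R)\) by a translation and a modulation, and
the Schwartz functions form a finitely generated projective module over its smooth
subalgebra. These \emph{Heisenberg modules} go back to Connes \cite{Connes} and Rieffel
\cite{Rieffel}. Butler, Emerson and Schulz \cite{BES} study the spectral cycles obtained
by equipping them with the operators \(x\pm d/dx\). They stress that the cycle depends
on the real number \(t\), whereas the algebra sees only \(t\) mod \(\Z\). Their index
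formula is linear in \(t\), and they deduce from it the gap-labelling identity
\(\tau_*(\K_0(A_t))=\Z+\Z t\). For the \(2g\)-dimensional noncommutative torus
\(A_t^{\otimes g}\), indices are polynomials in \(t\), and the group of gap labels is
\begin{equation}\label{eq:labels}
\tau_*\bigl(\K_0(A_t^{\otimes g})\bigr)=\Z+\Z t+\cdots+\Z t^g .
\end{equation}

An index is a difference of two dimensions, and it is natural to ask whether each of them
obeys the same constraints. For \(g=1\) there is a complete answer. The operators
\(x\pm d/dx\) are holomorphic structures on the Heisenberg modules, and the module maps
which respect them are given by theta functions on an elliptic curve \(E\). For
irrational \(t\), Polishchuk and Schwarz \cite{PS}, \cite{Pol:class} identified the
holomorphic bundles over \(A_t\) with the heart of a t-structure on the derived category
\(D^b(E)\). In particular the kernel of a holomorphic map is again a bundle, so its
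dimension is a gap label. As \(t\) varies, the dimension of the kernel of a fixed matrix
of theta functions is piecewise linear.

In higher dimensions these kernel dimensions are known in algebraic geometry under another
name. Let \((X,\Theta)\) be a polarized abelian variety of dimension \(g\) and let
\(F\in D^b(X)\). Jiang and Pareschi \cite{JP} define the \emph{cohomological rank
functions} of \(F\) at a rational number \(t=a/b\), \(b>0\), by
\begin{equation}\label{eq:JP}
h^i_F(t):=b^{-2g}\,\dim H^i\bigl(X,[b]^*F\otimes\Theta^{ab}\otimes\alpha\bigr),
\end{equation}
where \([b]\) is multiplication by \(b\) and \(\alpha\in\Pic^0(X)\) is general. They
prove that \(h^i_F\) extends continuously to \(\R\), and that it is a polynomial on each
side of every rational point. The conjecture that \(h^i_F\) is piecewise polynomial, in
other words that its break points cannot accumulate at an irrational number, comes from
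\cite[Remark 2.8]{JP}; see also \cite{LR}. Lahoz and Rojas \cite{LR} described the
functions on abelian surfaces by means of stability conditions, and the conjecture has
just been proved for surfaces \cite{Surfaces}. In a parallel development, Polishchuk
\cite{Pol:boundary} proposes t-structures on abelian varieties attached to real divisor
classes, as models for the corresponding noncommutative tori. He relates them to the
functions \(h^i_F\) and studies them on surfaces.

In this article we show that the conjecture is false in every dimension \(g\ge3\). Let
\(E\) be any complex elliptic curve, and put
\[
\h=\tfrac52\bigl(\sqrt6-2\bigr).
\]
(There is a similar value in every real quadratic field.) Theorem \ref{thm:main} gives a
holomorphic map between Heisenberg modules over \(A_t^{\otimes3}\), and a vector bundle
\(\mathcal K\) on \(E^3\), such that the dimension of the cokernel of the map is
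\[
h^1_{\mathcal K}(t)\asymp(\h-t)^{3/2},\qquad 0<t<\h .
\]
Here \(\asymp\) means that the ratio lies between two positive constants.

Gap labelling for kernels fails as well. Theorem \ref{thm:labels} says that for
\(g\ge4\) the dimensions of kernels of holomorphic maps over \(A_\h^{\otimes g}\) generate
a group which is not finitely generated, so they are not confined to \eqref{eq:labels}.
For \(g\ge8\) one of them is transcendental, although \(\h\) is quadratic. We deduce that
for \(g\ge4\) no t-structure on \(D^b(E^g)\) computes the numbers \(h^i_F(\h)\). Thus
the theorem of Polishchuk and Schwarz does not extend to these tori.

The method is to reduce everything to graded modules over tensor powers of the algebra
\[
S=\C\langle x_1,\dots,x_m\rangle/(x_1^2+\cdots+x_m^2),
\]
one of the noncommutative projective lines of \cite{Piontkovski}. The reduction uses the
reflection functors of \cite{BGP}, together with a sequence of stable bundles on \(E\)
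whose slopes tend to \(-\h\), as in Polishchuk's work on real multiplication
\cite{Pol:RM}. The graded pieces of \(S\) grow like \(\lambda^n\), for a quadratic unit
\(\lambda\). Along the diagonal, the Hilbert function of a module with a finite free
resolution over \(S^{\otimes3}\) is eventually a combination of \(\lambda^{\pm n}\) and
\(\lambda^{\pm3n}\). The main construction is a finitely presented module for which it is
a nonzero constant. This is in the spirit of Stallings' example \cite{Stallings} in a
product of free groups. For Theorem \ref{thm:labels} we let a similar module over
\(S^{\otimes2}\) degenerate, and obtain Jordan blocks of every size with geometrically
decreasing frequencies. The idea of extracting exotic von Neumann dimensions from such a
supply of finite blocks is borrowed from work on the Atiyah problem for groups
\cite{GLSZ}, \cite{Austin}, \cite{Grabowski}.

We do not take up the zeta functions of flows which are the other subject of \cite{BES}.
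Our examples all occur at parameters with real multiplication, and we do not know whether
break points can accumulate at a transcendental number. We also do not know whether gap
labelling for kernels fails when \(g=3\).

\section{Holomorphic maps from the canonical commutation relations}

Throughout, \(E=\C/\Gamma\) is an elliptic curve, with \(\Gamma\) scaled to have area
\(1\), and \(X=E^g\) carries the product principal polarization \(\Theta\). We fix an
integer \(k\ge3\) with \(k\not\equiv2\) mod \(4\), and set
\begin{equation}\label{eq:parameters}
m=4k-2,\qquad \lambda=\frac{m+\sqrt{m^2-4}}{2},\qquad \h=\frac{m}{\lambda-1}.
\end{equation}
The value of \(\h\) in the Introduction corresponds to \(k=3\). If \(x^2-Dy^2=1\) with
\(x,y\) positive integers, then \(k=x^2\) gives \(\lambda=(x+y\sqrt D)^2\). So every real
quadratic field occurs.

For \(t>0\) let \(\Fock_t\) be the Hilbert space of entire functions on \(\C\) with norm
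\(\|f\|^2=t\int|f|^2e^{-\pi t|z|^2}\). The Weyl operators
\[
W_t(w)f(z)=e^{\pi t(z\bar w-|w|^2/2)}f(z-w)
\]
are unitary, and those with \(w\in\Gamma\) define a representation of \(A_t\). The
Bargmann transform identifies \(\Fock_t\) with \(L^2(\R)\), and the operators \(z\) and
\(d/dz\) with multiples of \(x-d/dx\) and \(x+d/dx\). Thus \(\Fock_t\) is the Hilbert space
completion of a Heisenberg module, and we use the same name for it.

The entire functions fixed by \(W_m(\Gamma)\) form the space \(V=H^0(E,L)\) of sections of
a line bundle \(L\) of degree \(m\). We fix a basis \(x_1,\dots,x_m\) of \(V\).
Multiplication by an element of \(V\) is a bounded operator \(\Fock_t\to\Fock_{t+m}\). It
commutes with \(A_t=A_{t+m}\) and with the creation operator \(z\).

\begin{definition}
For \(\epsilon\in\{0,1\}^g\) let
\(L^\epsilon=L^{\epsilon_1}\boxtimes\cdots\boxtimes L^{\epsilon_g}\). By a
\emph{holomorphic map} in dimension \(g\) we mean a morphism
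\(\phi\colon\mathcal E\to\mathcal E'\) between finite direct sums of the line bundles
\(L^\epsilon\) on \(X\). Replacing each \(L^\epsilon\) by
\(\Fock_{t+m\epsilon_1}\otimes\cdots\otimes\Fock_{t+m\epsilon_g}\) gives a bounded
\(A_t^{\otimes g}\)-linear operator \(\phi_t\), for each \(t>0\). We write
\(\kappa_\phi(t)\) for the von Neumann dimension of its kernel, and \(c_\phi(t)\) for that
of the orthogonal complement of its range.
\end{definition}

Recall how this dimension is computed. For \(w\in\C^g\) let \(e_w\) be the unit vector
obtained by applying the Weyl operator at \(w\) to the function \(1\). A closed invariant
subspace of \(\Fock_{\ell_1}\otimes\cdots\otimes\Fock_{\ell_g}\), with projection \(\Pi\),
has dimension
\begin{equation}\label{eq:dimension}
\ell_1\cdots\ell_g\int_X\langle \Pi e_w,e_w\rangle\,dw .
\end{equation}
For a subspace of a direct sum one adds the contributions of the summands. By polar
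decomposition, \(\kappa_\phi-c_\phi\) is the difference of the dimensions of the source
and the target. It is a polynomial in \(t\), of degree at most \(g\), with integer
coefficients.

\begin{lemma}\label{lem:continuity}
The functions \(\kappa_\phi\) and \(c_\phi\) are continuous, and if \(c_\phi(t)=0\) then
\(c_\phi(t')=0\) for all \(t'>t\). If \(F\) is the complex \(\mathcal E\to\mathcal E'\) in
degrees \(0\) and \(1\), then for \(t>0\)
\[
h^0_F(t)=\kappa_\phi(t),\qquad h^1_F(t)=c_\phi(t),\qquad h^i_F(t)=0\quad(i\ne0,1).
\]
\end{lemma}

\begin{proof}
Multiplication \(M\colon\Fock_\ell\otimes\Fock_\delta\to\Fock_{\ell+\delta}\) is a
coisometry, with \(M^*e_w=e_w\otimes e_w\). We apply it in each variable and each summand.
Let \(\Pi_t\) be the projection on the kernel of \(\phi_t\), or on the closure of its
range. Since \(\phi\) commutes with multiplication by functions, the positive contraction
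\(M(\Pi_t\otimes1)M^*\) has range in that of \(\Pi_{t+\delta}\). Hence
\[
M(\Pi_t\otimes1)M^*\le\Pi_{t+\delta}.
\]
This shows that dense range persists when \(t\) increases. By \eqref{eq:dimension} it also
shows that the dimensions of the kernel and of the closed range are both nondecreasing.
Their sum is a polynomial, so both are continuous.

If \(t=a/b\), the Weyl operators of \(b\Gamma^g\) commute. Diagonalizing them (the
Bloch--Floquet decomposition) writes \(\phi_t\) as the direct integral, over
\(\alpha\in\Pic^0(X)\), of the maps
\[
H^0([b]^*\mathcal E\otimes\Theta^{ab}\otimes\alpha)\to
H^0([b]^*\mathcal E'\otimes\Theta^{ab}\otimes\alpha).
\]
The dimension of the kernel of \(\phi_t\) relative to \(b\Gamma^g\) is therefore the
generic dimension of the kernels of these maps, and likewise for the cokernel. The index of
\(b\Gamma^g\) in \(\Gamma^g\) is \(b^{2g}\), and ample line bundles on \(X\) have no higher
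cohomology. So the formulas follow from \eqref{eq:JP} for rational \(t\), and by continuity
in general.
\end{proof}

We are going to compute \(c_\phi\) on \((0,\h]\) by linear algebra. Let \(S\) be the graded
algebra of the Introduction, with \(S_1=V\), and let \(s_n=\dim S_n\), so that
\(s_{-1}=0\).

\begin{lemma}\label{lem:recurrence}
Let \(M\) be a graded right \(S\)-module generated by a finite-dimensional space \(M_0\),
with relations in degree \(1\). Suppose that some \(x_a\) is injective on \(M_0\). Then for
\(i\ge1\) the sequence
\[
0\to M_{i-1}\to M_i\otimes V\to M_{i+1}\to0
\]
is exact, where the first map is \(q\mapsto\sum_c qx_c\otimes x_c\). In particular
\(s_{n+1}=ms_n-s_{n-1}\), and \(s_n\sim\lambda^{n+1}/(\lambda-\lambda^{-1})\).
\end{lemma}

\begin{proof}
Only the injectivity of the first map needs proof. It holds if some \(x_a\) is injective
on \(M_{i-1}\). In that case \(x_b\) is injective on \(M_i\) for any \(b\ne a\), because
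\(q'\otimes x_b=\sum_c qx_c\otimes x_c\) forces \(qx_a=0\). Now use induction.
\end{proof}

A \emph{Kronecker module} is a pair of finite-dimensional spaces \(R=(R_0,R_1)\) with
linear maps \(x_1,\dots,x_m\colon R_0\to R_1\). Let \(P_n=(S_{n-1},S_n)\), with the \(x_a\)
acting by left multiplication. The reflection functor
\[
\Sigma R=\Bigl(R_1,\ (V\otimes R_1)\big/\bigl\{\textstyle\sum_a x_a\otimes x_ar\;:\;
r\in R_0\bigr\}\Bigr),
\]
where \(x_a\) acts by \(r\mapsto x_a\otimes r\), is additive and satisfies
\(\Sigma P_n=P_{n+1}\).

Given Kronecker modules \(R^1,\dots,R^g\) and a holomorphic map \(\phi\), we may replace
each \(L^\epsilon\) by \(R^1_{\epsilon_1}\otimes\cdots\otimes R^g_{\epsilon_g}\). The result
is a linear map \(\phi(R^1,\dots,R^g)\), additive in each argument. Put
\[
d_\phi(n_1,\dots,n_g):=\dim\coker\phi(P_{n_1},\dots,P_{n_g}).
\]
For \(n\ge0\) put also \(r_n=s_n-s_{n-1}\) and \(t_n=ms_{n-1}/r_n\), and let \(r_{-1}=1\).
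The identity \(s_n^2-s_{n-1}s_{n+1}=1\) gives
\begin{equation}\label{eq:tn}
t_{n+1}-t_n=\frac{m}{r_nr_{n+1}},\qquad 0=t_0<t_1<\cdots\to\h,\qquad
\h-t_n\asymp\lambda^{-2n}.
\end{equation}

\begin{lemma}\label{lem:helix}
There are stable bundles \(G_{-1}=L\), \(G_0=\OO,G_1,G_2,\dots\) on \(E\), with \(G_n\) of
rank \(r_n\) and slope \(-t_n\) for \(n\ge0\), and bases \(x_1,\dots,x_m\) of
\(\Hom(G_n,G_{n-1})\) extending the given one, such that the sequences
\[
0\to G_{n+1}\to V\otimes G_n\to G_{n-1}\to0
\]
are exact. Here the first map is \(\sum_ax_a\otimes x_a\) and the second is evaluation.
\end{lemma}

\begin{proof}
Suppose that \(G_{n-1}\), \(G_n\) and the basis have been constructed. The cone of the
evaluation map is the image of \(G_{n-1}\) under the twist along \(G_n\), which is an
autoequivalence of \(D^b(E)\) \cite{ST}. So the cone is a simple object, and on an elliptic
curve it must be a shift of a stable sheaf. Its rank is \(r_{n-1}-mr_n=-r_{n+1}<0\).
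Therefore evaluation is surjective, and its kernel \(G_{n+1}\) is stable, of rank
\(r_{n+1}\) and degree \(-ms_n\). The \(m\) components of \(G_{n+1}\to V\otimes G_n\) are
linearly independent, since \(\Hom(G_{n-1},G_n)=0\). By Riemann--Roch and \eqref{eq:tn},
they form a basis of \(\Hom(G_{n+1},G_n)\).
\end{proof}

\begin{proposition}\label{prop:formula}
For \(t>0\) in \([t_n,t_{n+1}]\) put \(\mu_n=r_{n+1}(t_{n+1}-t)\) and
\(\mu_{n+1}=r_n(t-t_n)\). Then
\begin{equation}\label{eq:interpolation}
c_\phi(t)=\sum_{n_1,\dots,n_g\in\{n,n+1\}}\mu_{n_1}\cdots\mu_{n_g}\,d_\phi(n_1,\dots,n_g).
\end{equation}
Consequently
\begin{equation}\label{eq:limit}
c_\phi(\h)=(\lambda\h)^g\lim_{n\to\infty}\frac{d_\phi(n,\dots,n)}{s_n^{\,g}} .
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume that \(t=a/b\) lies in the interior of the interval. Let \(W\)
be the direct image under \([b]\) of a line bundle of degree \(ab\) on \(E\). It is
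semistable, of rank \(b^2\) and slope \(t\). Consider the Kronecker modules
\[
R^{(j)}=\bigl(H^0(G_j\otimes W),\,H^0(G_{j-1}\otimes W)\bigr).
\]
By the projection and K\"unneth formulas, it suffices to show that
\[
R^{(0)}\cong P_n^{\,\oplus b^2\mu_n}\oplus P_{n+1}^{\,\oplus b^2\mu_{n+1}}
\]
for every such \(W\). By semistability, \(H^1(G_j\otimes W)=0\) for \(j\le n\), and
\(H^0(G_{n+1}\otimes W)=0\). The sequences of Lemma \ref{lem:helix} then show that
\(R^{(j)}=\Sigma R^{(j+1)}\) for \(j<n\), and give an exact sequence
\[
0\to V\otimes H^0(G_n\otimes W)\to H^0(G_{n-1}\otimes W)\to H^1(G_{n+1}\otimes W)\to0 .
\]
So \(R^{(n)}\) is the sum of \(\dim H^0(G_n\otimes W)=b^2\mu_{n+1}\) copies of \(P_1\) and
\(\dim H^1(G_{n+1}\otimes W)=b^2\mu_n\) copies of \(P_0\). Applying \(\Sigma^n\) proves
\eqref{eq:interpolation}.

In particular \(c_\phi(t_n)=(m/r_n)^gd_\phi(n,\dots,n)\). Since \(ms_n/r_n\to\lambda\h\),
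formula \eqref{eq:limit} follows from Lemma \ref{lem:continuity}.
\end{proof}

\section{Dimension functions and real multiplication}

\begin{theorem}\label{thm:main}
There is a holomorphic map \(\phi\colon\mathcal E\to\mathcal E'\) in dimension \(3\) such
that
\[
c_\phi(t)\asymp(\h-t)^{3/2}\quad\text{for }0<t<\h,\qquad
c_\phi(t)=0\quad\text{for }t\ge\h .
\]
It is surjective as a map of sheaves. Its kernel \(\mathcal K\) is thus a vector bundle on
\(E^3\), with \(h^1_{\mathcal K}(t)=c_\phi(t)\) for \(t>0\).
\end{theorem}

We first draw the consequences.

\begin{corollary}
Cohomological rank functions on complex abelian varieties of dimension \(g\) are all
piecewise polynomial if and only if \(g\le2\). For \(g\ge3\) there is a vector bundle on
\(E^g\) whose function \(h^1\) has infinitely many break points in a bounded interval.
\end{corollary}

\begin{proof}
The positive statement is the result of \cite{JP}, \cite{LR} for curves and of
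\cite{Surfaces} for surfaces. For \(g\ge3\) take \(\mathcal K\boxtimes\OO_{E^{g-3}}\), whose
function \(h^1\) is \(t^{g-3}c_\phi(t)\) for \(t>0\). By \eqref{eq:interpolation} it is a
polynomial on each interval \((t_n,t_{n+1})\). No polynomial vanishes to order \(3/2\) at
\(\h\), so infinitely many \(t_n\) are break points.
\end{proof}

For \(F\in D^b(X)\) put \(\chi_F(t)=\int_X\ch(F)e^{t\Theta}\). By Riemann--Roch this equals
\(\sum_i(-1)^ih^i_F(t)\). It is a polynomial of degree at most \(g\), with integer
coefficients, because the Chern character is integral on a torus. Say that an exact
triangle \(F'\to F\to F''\) \emph{truncates \(F\) at \(t\)} if
\[
h^i_{F'}(t)=0\quad(i>0),\qquad h^i_{F''}(t)=0\quad(i\le0).
\]
For rational \(t\) every object has such a triangle. It comes from the standard t-structure
by way of a Fourier--Mukai transform.

\begin{lemma}\label{lem:truncation}
Let \(F\) be the two-term complex of a holomorphic map \(\phi\). If \(F'\to F\to F''\)
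truncates \(F\) at a real number \(t>0\), then \(c_\phi(t)=-\chi_{F''}(t)\).
\end{lemma}

\begin{proof}
The long exact cohomology sequence gives
\(|h^i_F-h^i_{F''}|\le h^i_{F'}+h^{i+1}_{F'}\) on \(\Q\), and hence on \(\R\). So
\(h^i_{F''}(t)=h^i_F(t)\) for \(i\ge1\). By Lemma \ref{lem:continuity}, the only term of
\(\chi_{F''}(t)\) which can be nonzero is \(-h^1_{F''}(t)=-c_\phi(t)\).
\end{proof}

\begin{corollary}
No exact triangle truncates \(\mathcal K\) at all the points of a sequence increasing
strictly to \(\h\). In particular, the truncations of \(\mathcal K\) at rational \(t<\h\)
do not stabilize as \(t\to\h\). \qed
\end{corollary}

We turn to the construction. For \(g\ge2\), let \(B\) be the quotient of the free algebra
on \(x_1,\dots,x_m\) by the relations
\[
\sum_a x_a\,w\,x_a=0,\qquad w\text{ a word of length }g-1 .
\]
Split a word into \(g\) subwords, according to the positions of its letters mod \(g\). The
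relations of \(B\) become the relations of \(S\) in the separate subwords. Thus each
\(B_l\) is a tensor product of \(g\) graded pieces of \(S\). In particular
\(B_{gn}=S_n^{\otimes g}\), and multiplication of such elements is componentwise.

Let \(Q\) be a graded right \(B\)-module generated by \(Q_0\), with all its relations in
degrees at most \(g\). Let \(I\) be the kernel of \(Q_0\otimes V^{\otimes g}\to Q_g\). The
inclusion \(I\subset Q_0\otimes V^{\otimes g}\) defines a holomorphic map
\(\phi\colon I\otimes\OO\to Q_0\otimes L^{(1,\dots,1)}\), and
\begin{equation}\label{eq:presentation}
\coker\phi(P_n,\dots,P_n)=Q_{gn}.
\end{equation}
We want such a module, for \(g=3\), with \(\dim Q_n\) constant. It will come from two
matrices of signs.

\begin{lemma}\label{lem:signs}
Let \(l\ge3\) with \(l\not\equiv2\) mod \(4\). There is a \(2l\)-by-\(2l\) matrix \(\Had\)
with entries \(\pm1\), such that the kernels of \(\Had\) and of its transpose both consist
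of the constant vectors.
\end{lemma}

\begin{proof}
Take the circulant matrix whose first row consists of \(l\) entries \(1\) followed by
\(l\) entries \(-1\), with the two middle entries interchanged. Its eigenvalues are the
values at the \(2l\)-th roots of unity of
\[
f(T)=(1-T^l)(1+T+\cdots+T^{l-1})-2T^{l-1}(1-T).
\]
If \(T^l=1\), then \(f(T)\) vanishes only for \(T=1\). If \(T^l=-1\), then
\(f(T)=2(1+T^2)/(T-T^2)\). This is nonzero, since \((\pm i)^l\ne-1\).
\end{proof}

\begin{lemma}\label{lem:sigma}
There is an \(m\)-by-\(m\) matrix \(\sigma\) with entries \(\pm1\), such that the vectors
\((\sigma_{ca}\sigma_{ab})_a\), for \(1\le b,c\le m\), span exactly the hyperplane of
vectors with sum zero.
\end{lemma}

\begin{proof}
We must arrange that \(\sigma\diag(w)\sigma=0\) if and only if \(w\) is constant. Take
\(\Had\) from Lemma \ref{lem:signs} with \(l=k\), indexed by \(\{0,\dots,2k-1\}\). As the
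index set for \(\sigma\) use the \(m=4k-2\) pairs \(a=(a',a'')\) in which exactly one
coordinate is \(0\). Put \(\delta_a=1\) if \(a'=0\), and \(\delta_a=-1\) otherwise. Define
\[
\sigma_{ab}=\delta_a\,\Had_{a''b'} .
\]
Given \(w\), let \(M\) be the \(2k\)-by-\(2k\) matrix with \(M_{a'a''}=\delta_aw_a\), and
with its other entries zero. Then
\((\sigma\diag(w)\sigma)_{cb}=\delta_c(\Had M\Had)_{c''b'}\), and both \(c''\) and \(b'\)
take all values. Now \(\Had M\Had=0\) exactly when the bilinear form \(M\) vanishes on
pairs of vectors with sum zero. That is,
\[
M_{ij}-M_{i0}-M_{0j}+M_{00}=0\qquad(i,j\ne0).
\]
This says that \(w_{(i,0)}=w_{(0,j)}\) for all \(i,j\neq0\), which means that \(w\) is
constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let \(U\) be the twisted group algebra of \((\Z/2)^{3m}\) generated by involutions
\(Z^n_a\), for \(n\in\Z/3\) and \(1\le a\le m\), with
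\[
Z^n_aZ^n_b=Z^n_bZ^n_a,\qquad Z^n_aZ^{n+1}_b=\sigma_{ab}\,Z^{n+1}_bZ^n_a .
\]
Put \(Q_n=U\) for every \(n\ge0\), and let \(x_a\colon Q_n\to Q_{n+1}\) be right
multiplication by \(Z^n_a\). For \(n\geq0\) consider the maps
\begin{equation}\label{eq:three}
Q_n\otimes V^{\otimes2}\to Q_{n+3}\otimes V\to Q_{n+4},
\end{equation}
where the first is \(q\otimes x_b\otimes x_c\mapsto\sum_aq\,x_ax_bx_c\otimes x_a\) and the
second is the action. Identify \(Q_{n+3}\otimes V\) with \(U\otimes\C^m\), by letting
\(qZ^n_a\otimes x_a\) correspond to \(q\) tensored with the \(a\)-th basis vector. The
second map becomes the sum of the coordinates. Since
\[
Z^n_aZ^{n+1}_bZ^{n+2}_c=\sigma_{ca}\sigma_{ab}\,Z^{n+1}_bZ^{n+2}_cZ^n_a,
\]
the image of the first map is \(U\) tensored with the span in Lemma \ref{lem:sigma}. Hence
\eqref{eq:three} is exact in the middle, and its second map is onto.

It follows that \(Q\) is a \(B\)-module generated by \(Q_0\), and that its relations in
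degrees at most \(3\) imply all the others. Indeed, let \(Q'\to Q\) be the module with only
these relations, and suppose that \(Q'=Q\) in degrees up to \(n+3\). Then \(Q'_{n+4}\) is a
quotient of the cokernel of the first map in \eqref{eq:three}, which is \(Q_{n+4}\). So
\(Q'=Q\) by induction.

Let \(\phi\) be the associated holomorphic map. By \eqref{eq:presentation},
\(d_\phi(n,n,n)=\dim U\) for all \(n\). The cokernels of the maps
\(\phi(P_{n_1},P_{n_2},P_{n_3})\) form a right \(S^{\otimes3}\)-module generated in degree
zero. Raising one index by \(1\) therefore multiplies \(d_\phi\) by at most \(m\), and so
\[
1\le d_\phi(n_1,n_2,n_3)\le m^3\dim U\qquad\text{for }n_1,n_2,n_3\in\{n,n+1\}.
\]
On \([t_n,t_{n+1}]\) the sum \(\mu_n+\mu_{n+1}\) lies between \(m/r_{n+1}\) and \(m/r_n\).
By \eqref{eq:interpolation} and \eqref{eq:tn}, we have there
\[
c_\phi(t)\asymp\lambda^{-3n}\asymp(\h-t)^{3/2},
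\]
with constants independent of \(n\). Lemma \ref{lem:continuity} now gives
\(c_\phi(t)=0\) for \(t\ge\h\).

In particular \(\phi_\h\) has dense range. Evaluation at any point of \(\C^3\) is a
continuous surjection from the target of \(\phi_\h\) to the fibre of \(\mathcal E'\). So
\(\phi\) is onto on every fibre, and the complex \(\mathcal E\to\mathcal E'\) is
quasi-isomorphic to the vector bundle \(\mathcal K\).
\end{proof}

\section{Gap labels of holomorphic maps}

The numbers \(\kappa_\phi(t)\) and \(c_\phi(t)\) differ by an element of the group
\eqref{eq:labels}. For the map of Theorem \ref{thm:main} they both belong to this group,
for every \(t>0\). We now construct maps for which they do not.

\begin{theorem}\label{thm:labels}
Let \(\phi\) range over the holomorphic maps in dimension \(g\).
\begin{itemize}
\item[a)] If \(g\ge4\), the numbers \(\kappa_\phi(\h)\) lie in no finitely generated
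subgroup of \(\R\).
\item[b)] If \(g\ge8\), one of the numbers \(\kappa_\phi(\h)\) is transcendental.
\end{itemize}
The same statements hold for \(c_\phi(\h)\).
\end{theorem}

Note that \(\kappa_\phi=h^0_{\ker\phi}\) on \((0,\infty)\), so these numbers are values of
cohomological rank functions of coherent sheaves.

\begin{corollary}\label{cor:tstructure}
Let \(g\ge4\).
\begin{itemize}
\item[a)] There is a holomorphic map for which the kernel of \(\phi_\h\) is not isomorphic
to the Hilbert space completion of any finitely generated projective
\(A_\h^{\otimes g}\)-module.
\item[b)] There is no t-structure on \(D^b(E^g)\) such that \(h^i_F(\h)=0\) whenever
\(F\in D^{\le0}\) and \(i>0\), and whenever \(F\in D^{\ge0}\) and \(i<0\).
\end{itemize}
\end{corollary}

\begin{proof}
The dimension of a module as in a) lies in the finitely generated group \eqref{eq:labels}.
A t-structure as in b) would truncate every object at \(\h\). By Lemma
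\ref{lem:truncation}, every \(c_\phi(\h)\) would then lie in the same group.
\end{proof}

\begin{remark}
Let \((D_t^{\le0},D_t^{\ge0})\) be the Fourier--Mukai t-structure at a rational number
\(t\). Suppose that a t-structure satisfies \(D^{\le0}\subset D_t^{\le0}\) for all rational
\(t>\h\), and \(D^{\ge0}\subset D_t^{\ge0}\) for all rational \(t<\h\). By continuity it
has the property in b). So for \(g\ge4\) no t-structure interpolates between the rational
ones at \(\h\).
\end{remark}

The proof has two steps. We first construct a pencil of holomorphic maps in dimension
\(2\) with Jordan blocks of all sizes. We then compare these sizes by means of linear
equations.

From now on \(B\) is the algebra of the previous section with \(g=2\). Thus
\(B_l=S_{\lceil l/2\rceil}\otimes S_{\lfloor l/2\rfloor}\). Let \(\beta_l=\dim B_l\), with
\(\beta_l=0\) for \(l<0\). If \((f_i)\) and \((f_i')\) satisfy the recurrence of Lemma
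\ref{lem:recurrence}, then the sequence \(f_{\lceil l/2\rceil}f'_{\lfloor l/2\rfloor}\)
satisfies the recurrence with characteristic polynomial
\begin{equation}\label{eq:charpoly}
(T^2-1)(T^2-mT+1)=T^4-mT^3+mT-1 .
\end{equation}
This applies to \((\beta_l)_{l\ge-3}\). For a graded right \(B\)-module \(M\), consider the
complex
\[
C_n(M)\colon\qquad 0\to M_{n-4}\to M_{n-3}\otimes V\to M_{n-1}\otimes V\to M_n\to0,
\]
in homological degrees \(3,2,1,0\). Its maps are \(q\mapsto\sum_bqx_b\otimes x_b\), then
\(q\otimes x_b\mapsto\sum_aqx_ax_b\otimes x_a\), and then the action. For \(M=B\) and
\(n\ge1\) this complex is exact. Exactness in degrees \(0\) and \(1\) is the presentation
of \(B\). In degree \(3\) it follows from Lemma \ref{lem:recurrence}, and in degree \(2\)
from counting dimensions with \eqref{eq:charpoly}. So the complexes \(C_n(B)\) form a free
resolution of \(\C\), and \(C_n(M)\) computes \(\Tor^B_*(M,\C)_n\).

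Take an \(m\)-by-\(m\) matrix \(\Had\) from Lemma \ref{lem:signs}, with \(l=2k-1\). Let
\(U\) now be the twisted group algebra of \((\Z/2)^{2m}\), generated by involutions
\(Z^n_a\), \(n\in\Z/2\), with
\[
Z^n_aZ^n_b=Z^n_bZ^n_a,\qquad Z^0_aZ^1_b=\Had_{ab}\,Z^1_bZ^0_a .
\]
Let \(u\) be a central indeterminate, and define vectors \(\omega^n\in\C[u]^m\), for
\(n\in\Z/4\), by
\[
\omega^0=(u,1,\dots,1),\qquad\omega^2=(1,u,\dots,u),\qquad
\omega^1=\omega^3=(1,\dots,1).
\]
Put \(Q_n=U[u]\) for \(n\ge0\), and let \(x_a\colon Q_n\to Q_{n+1}\) be right
multiplication by \(\omega^n_aZ^n_a\). The products \(\omega^n_a\omega^{n+2}_a\) do not
depend on \(a\), and the rows and columns of \(\Had\) sum to zero. Hence \(Q\) is a graded
\(B[u]\)-module, generated by \(Q_0\).

Let \(e=(m-2)\dim U\). List the integers \(n\ge4\) congruent to \(0\) or \(1\) mod \(4\) as
\(n_1=4\), \(n_2=5\), \(n_3=8\), \(n_4=9\), and so on.

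\begin{lemma}\label{lem:tor}
We have \(H_1(C_n(Q))\cong(\C[u]/(u))^e\) if \(n\) is one of the \(n_j\), and
\(H_1(C_n(Q))=0\) for all other \(n\ge3\). For \(n\ge4\) the other homology groups of
\(C_n(Q)\) vanish.
\end{lemma}

\begin{proof}
Absorb the involutions into the bases, as in the proof of Theorem \ref{thm:main}. For
\(n\ge4\), the complex \(C_n(Q)\) becomes the tensor product of \(U\) with
\[
\C[u]\xrightarrow{\ \omega^{n-4}\ }\C[u]^m\xrightarrow{\ D\ }\C[u]^m
\xrightarrow{\ \omega^{n-1}\ }\C[u],\qquad
D=\diag(\omega^{n-3})\,\Had'\,\diag(\omega^{n-2}),
\]
where \(\Had'\) is \(\Had\) or its transpose. For \(n=3\) the first term is absent. Each
\(\omega^j\) has an entry \(1\), and \(D\) has rank \(m-1\). So the only homology, for
\(n\ge4\), is in degree \(1\). For \(n\ge3\) the homology in degree \(1\) is the torsion
submodule of \(\coker D\).

One of the two diagonal factors of \(D\) is the identity, and the other is
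\(\diag(\omega^0)\) or \(\diag(\omega^2)\). Multiplying \(D\) by the remaining one of these
two matrices gives \(u\Had'\). So every nonzero invariant factor of \(D\) is \(1\) or
\(u\), and the number equal to \(1\) is the rank of \(D\) at \(u=0\). Any \(m-1\) rows, or
columns, of \(\Had\) are independent. This rank is therefore \(m-1\) when \(\omega^0\)
occurs. It is \(1\) when \(\omega^2\) occurs, which happens for \(n\equiv0,1\) mod \(4\).
\end{proof}

Let \(N^j\) be the \(B[u]\)-module generated by \(Q_0\), subject to the relations of \(Q\)
of degree less than \(n_j\). Write \(N=N^1\).

\begin{proposition}\label{prop:jordan}
Each \(N_l\) is a \(\C[u]\)-module of rank \(\dim U\), whose torsion is a direct sum of
modules \(\C[u]/(u^i)\). The number of summands with \(i\ge j\) is \(e\,\beta_{l-n_j}\).
\end{proposition}

\begin{proof}
Choose a graded free resolution \(\Res\) of \(Q\) over \(B[u]\), with
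\(\Res_0=Q_0\otimes B\). Let \(\Res^{<n}\) be the subcomplex spanned by the generators of
degree less than \(n\), so that \(N^j=H_0(\Res^{<n_j})\). The quotient
\(\Res^{<n+1}/\Res^{<n}\) is \((\Res\otimes_B\C)_n\otimes B(-n)\). By Lemma \ref{lem:tor},
for \(n\ge4\) its homology is \(H_1(C_n(Q))\otimes B(-n)\), placed in degree \(1\). Hence
\(\Res/\Res^{<n}\) has homology only in degree \(1\), and so \(H_1(\Res^{<n})=0\). The long
exact sequences now give
\begin{equation}\label{eq:step}
0\to B(-n_j)^e\to N^j\to N^{j+1}\to0,
\end{equation}
where \(u\) acts as zero on the first term. As \(N^j_l=Q_l\) for \(l<n_j\), this proves the
first statement. For the second it is enough to show that the first term of
\eqref{eq:step} is the whole kernel of \(u\) on \(N^j\). For then \(N^j\) is the quotient
of \(N\) by the kernel of \(u^{j-1}\). The kernel of \(u\) on \(N^j_l\) has dimension
\(\dim(N^j/uN^j)_l-\dim U\). So we must prove that
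\begin{equation}\label{eq:bound}
\dim(N^j/uN^j)_{n_j-3+l}\le\dim U+e\,\beta_{l-3}\qquad(l\ge3).
\end{equation}

In the degrees \(n_j-3\), \(n_j-2\) and \(n_j-1\), the module \(N^j/uN^j\) agrees with
\(Q/uQ\). In one of the two steps between these degrees the vector \(\omega^2\) occurs, so
\(x_1\) acts by an involution and the other \(x_a\) act by zero. In the other step all the
\(x_a\) act by involutions. Up to the order of the factors, the resulting map
\(U\otimes V\otimes V\to U\) is thus the tensor product of two maps. The first is the
coordinate \(V\to\C\) of \(x_1\). The second is a map \(U\otimes V\to U\) in which every
\(x_a\) acts invertibly.

Let \(M'\) and \(M''\) be the right \(S\)-modules generated by \(\C\) and by \(U\), with
the kernels of these two maps as their relations. Lemma \ref{lem:recurrence} gives
\(\dim M'_i=r_{i-1}\) and \(\dim M''_i=r_{i-1}\dim U\). The space in \eqref{eq:bound} is a
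quotient of \(M'_i\otimes M''_{i'}\), where \(i\) and \(i'\) are \(\lceil l/2\rceil\) and
\(\lfloor l/2\rfloor\) in some order. Finally,
\[
r_{\lceil l/2\rceil-1}\,r_{\lfloor l/2\rfloor-1}=1+(m-2)\beta_{l-3}.
\]
Indeed, both sides satisfy the recurrence \eqref{eq:charpoly}, and both take the values
\(1,1,1,m-1\) at \(l=0,1,2,3\). This proves \eqref{eq:bound}.
\end{proof}

Since \(H_1(C_3(Q))=0\), the module \(N\) has all its relations in degrees at most \(2\).
The map \(Q_0\otimes V\otimes V\to Q_2\) is given by
\(q\otimes x_a\otimes x_b\mapsto\omega^0_a\,qZ^0_aZ^1_b\). Its kernel is spanned over
\(\C[u]\) by the elements
\[
q\otimes x_a\otimes x_b-\omega^0_a\,qZ^0_aZ^1_bZ^1_1Z^0_2\otimes x_2\otimes x_1,
\qquad q\in U,
\]
which have degree at most \(1\) in \(u\). As in \eqref{eq:presentation}, we obtain two
holomorphic maps \(\phi^0,\phi^1\) in dimension \(2\), with the same source and target,
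such that
\[
N_{2n}=\coker\bigl(\phi^0(P_n,P_n)+u\,\phi^1(P_n,P_n)\bigr)
\]
as a \(\C[u]\)-module.

Let \(\psi_0,\psi_1\colon Y\to Y'\) be the transposes of \(\phi^0(P_n,P_n)\) and
\(\phi^1(P_n,P_n)\). The dimensions of \(Y\) and \(Y'\) are \(O(s_n^2)\). By Proposition
\ref{prop:jordan} and Kronecker's normal form for pencils \cite[Chapter XII]{Gantmacher},
the pair \((\psi_0,\psi_1)\) is a direct sum of the following blocks.
\begin{itemize}
\item[(i)] For each \(i\ge1\), there are
\(\nu_i=e(\beta_{2n-n_i}-\beta_{2n-n_{i+1}})\) \emph{Jordan blocks of size \(i\)}. On these
\(Y=Y'=\C[x]/(x^i)\), with \(\psi_0=x\) and \(\psi_1=1\).
\item[(ii)] There is one block on which \(\psi_0\) is injective.
\item[(iii)] There are \(\dim U\) blocks on which \(\psi_0\) is onto, with one-dimensional
kernel.
\end{itemize}
As \(n\to\infty\) we have \(\nu_i/s_n^2\to\rho_i:=e(\lambda^{-n_i}-\lambda^{-n_{i+1}})\),
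and \(\nu_i/s_n^2=O(\lambda^{-2i})\) uniformly in \(n\). For even \(i\) we have
\(n_i=2i+1\) and \(n_{i+1}=2i+4\), so that
\begin{equation}\label{eq:rho}
\rho_i=\rho\,\lambda^{-2i}\quad(i\text{ even}),\qquad
\rho:=e(\lambda^{-1}-\lambda^{-4}).
\end{equation}

The second step reads off the size of a block by linear equations. Let \(Z=\coker\psi_0\),
and let \(\pi\colon Y\to Z\) be induced by \(\psi_1\). For \(\gamma\in GL_d(\C)\) let
\(\Sol_\gamma\) be the space of \(z\in Y\otimes Y\otimes\C^d\) satisfying
\[
(\psi_0\otimes\psi_1\otimes1-\psi_1\otimes\psi_0\otimes\gamma)\,z=0 .
\]
Write \(p=\pi\otimes1\otimes1\) and \(p'=1\otimes\pi\otimes1\). Fix a nonzero vector
\(v\in\C^d\) and a nonzero linear form \(\ell\) on \(\C^d\), and put
\(f(i)=\ell(\gamma^{i-1}v)\). Define a linear relation \(\mathcal R_f\) on \(Y\otimes Z\) as
follows. The pair \((\xi,\eta)\) belongs to \(\mathcal R_f\) if there are
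\(z\in\Sol_\gamma\) and \(z'\in\Sol_1\) with
\[
pz=pz',\qquad p'z=\xi\otimes v,\qquad \eta=(1\otimes1\otimes\ell)\,p'z' .
\]
We shall use the sequences \(f(i)=\zeta^i\) for \(\zeta\in\C^*\), \(f(i)=-2^i\) and
\(f(i)=i\). The first two come from \(d=1\), and the last from a unipotent matrix with
\(d=2\).

\begin{lemma}\label{lem:relation}
The relation \(\mathcal R_f\) is supported on \(\ker\psi_0\otimes Z\), and it is a direct
sum over the ordered pairs of blocks. For a pair of Jordan blocks of sizes \(i\) and \(j\),
the corresponding summand of \(\ker\psi_0\otimes Z\) is a line. On this line
\(\mathcal R_f\) is
\begin{itemize}
\item[a)] the graph of multiplication by \(f(i)\), if \(i=j\);
\item[b)] the set of all pairs, if \(i>j\);
\item[c)] the zero subspace, if \(i<j\).
\end{itemize}
On every other pair it is the zero subspace, unless the first block has type {\rm(iii)}.
\end{lemma}

\begin{proof}
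The equations respect the decomposition into blocks. Projecting the second factor of the
defining equation of \(\Sol_\gamma\) to \(Z\) shows that \(\psi_0\) kills the first factor
of \(p'z\). This gives the first statement. It also disposes of the pairs whose first block
has type (ii), or whose second block has type (iii).

If the first block is a Jordan block, we may regard \(z\) as a polynomial in \(x\).
Suppose that the second block has type (ii). The lowest nonzero coefficient of \(z\) would
then be killed by \(\psi_0\otimes\gamma\), and so \(z=0\).

For two Jordan blocks write \(z=\sum z_{ab}x^ay^b\), with \(0\le a<i\) and \(0\le b<j\).
The equation says that \(z_{a-1,b}=\gamma z_{a,b-1}\) for all such \(a,b\), where
coefficients with a negative index are zero. So the antidiagonals with
\(a+b<\max(i,j)-1\) vanish, and each of the others is determined by one of its entries,
which is arbitrary. Here \(p'z\) is the coefficient \(z_{i-1,0}\), and \(pz\) is
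\(z_{0,j-1}\). If \(i>j\), the first of these is arbitrary and the second is zero. If
\(i<j\), the first is zero. If \(i=j\), then \(z_{0,i-1}=\gamma^{i-1}z_{i-1,0}\). The three
cases follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:labels}]
It is enough to treat \(c_\phi(\h)\). Taking the external product of \(\phi\) with the
identity of \(\OO_E\) multiplies \(c_\phi(\h)\) by \(\h\). So we may assume that \(g=4\) in
a) and \(g=8\) in b). Let \(\Lambda_g\subset\R\) be the group generated by the numbers
\[
(\lambda\h)^{-g}c_\phi(\h)=\lim_{n\to\infty}d_\phi(n,\dots,n)/s_n^{\,g}
\]
of \eqref{eq:limit}, as \(\phi\) ranges over the holomorphic maps in dimension \(g\).

Consider a system of linear equations whose unknowns lie in \(g/2\)-fold tensor products of
the spaces \(Y\) and \(Y'\). Suppose that its coefficients are fixed linear combinations of
tensor products of \(\psi_0\), \(\psi_1\) and identity maps. Its matrix is then the
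transpose of \(\phi(P_n,\dots,P_n)\), for a holomorphic map \(\phi\) independent of \(n\).
So its solution space has dimension \(d_\phi(n,\dots,n)\). The projection of the solution
space to some of the unknowns has as its dimension a difference of two such numbers. An
equation in \(Z\) can be written as an equation in \(Y'\), by adding an unknown in \(Y\).
Consequently, for each of the spaces \(\mathcal X\) defined below,
\begin{equation}\label{eq:definable}
\lim_{n\to\infty}\dim\widetilde{\mathcal X}/s_n^{\,g}\in\Lambda_g,
\end{equation}
where \(\widetilde{\mathcal X}\) is the preimage of \(\mathcal X\) obtained on replacing
each factor \(Z\) by \(Y'\). We shall only use differences of dimensions of two subspaces
of the same space, and these do not change on passing to preimages.

a) Let \(\mathcal X(f)\) be the space of \(\xi\in Y\otimes Z\) with
\((\xi,\xi)\in\mathcal R_f\). The pairs of blocks whose first member has type (iii)
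contribute at most \(\dim U\cdot\dim Z=O(s_n^2)\) to its dimension. By Lemma
\ref{lem:relation},
\[
\dim\mathcal X(f)=\sum_{i>j}\nu_i\nu_j+\sum_{f(i)=1}\nu_i^2+O(s_n^2).
\]
Let \(\zeta\) be a root of unity of even order \(d\), and compare \(f(i)=\zeta^i\) with
\(f(i)=2^i\). By \eqref{eq:definable}, \eqref{eq:rho} and dominated convergence,
\(\Lambda_4\) contains
\[
\sum_{d\mid i}\rho_i^2=\frac{\rho^2}{\lambda^{4d}-1}.
\]
These are nonzero elements of \(\Q(\lambda)\). The conjugate of \(\lambda\) is
\(\lambda^{-1}\), so their norms tend to zero as \(d\to\infty\). The norms of the elements
of a finitely generated subgroup of \(\Q(\lambda)\) have a common denominator. Hence
\(\Lambda_4\) is contained in no finitely generated group.

b) Let \(\mathcal X(f,f')\) be the space of \(\xi\in(Y\otimes Z)^{\otimes2}\) for which
there is an \(\eta\) such that \((\xi,\eta)\) lies both in
\(\mathcal R_f\otimes(Y\otimes Z)\) and in \((Y\otimes Z)\otimes\mathcal R_{f'}\). It is a
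direct sum over quadruples of blocks. Those involving a block of type (iii) contribute
\(O(s_n^6)\) to its dimension. Among the rest, only quadruples of Jordan blocks can
contribute, with sizes \(i\ge j\) and \(i'\ge j'\). By Lemma \ref{lem:relation}, such a
quadruple contributes a line if one of the two inequalities is strict. If both are
equalities, it contributes a line exactly when \(f(i)=f'(i')\), and nothing otherwise. Thus
\[
\dim\mathcal X(f,f')=\Xi_n+\sum_{f(i)=f'(i')}\nu_i^2\nu_{i'}^2+O(s_n^6),
\]
where \(\Xi_n\) does not depend on \(f\) or \(f'\).

Take \(f'(i')=i'\), and compare \(f(i)=(-2)^i\) with \(f(i)=-2^i\). In the second case
there are no coincidences. In the first they occur at \((i,i')=(2j,4^j)\), for \(j\ge1\),
and both of these numbers are even. So by \eqref{eq:rho}, \(\Lambda_8\) contains
\[
\rho^4\,\Phi(\lambda^{-4}),\qquad\text{where}\quad
\Phi(z)=\sum_{j\ge1}\lambda^{-8j}z^{4^j}.
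\]
By Hadamard's gap theorem the unit circle is a natural boundary for \(\Phi\), so \(\Phi\)
is a transcendental function. It satisfies
\[
\Phi(z^4)=\lambda^8\Phi(z)-z^4 .
\]
We now apply Mahler's theorem \cite[Theorem 1.2]{Nishioka}, in the following form. Let a
transcendental power series have coefficients in a number field and converge in the unit
disc. Suppose that it satisfies \(\Phi(z^d)=c\,\Phi(z)+P(z)\), with \(d\ge2\), with
\(c\neq0\) algebraic, and with \(P\) a polynomial with algebraic coefficients. Then its
value at every nonzero algebraic point of the open disc is transcendental.

Hence \(\Lambda_8\) contains a transcendental number, and so one of its generators is
transcendental.
\end{proof}

\end{document}
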